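\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{eg}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\La}{\Lambda}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\CV}{\mathrm{CV}}
\newcommand{\cav}{\operatorname{cav}}

\begin{document}

\title{\bf Sharp Norm Estimates for Stochastic Hamilton--Jacobi Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the continuous Hamiltonians $H$ on $\R^d$ for which the equation $du=H(Du)\circ dB$, driven by a Brownian motion, is well posed. They form the closure of the smooth functions under an explicit family of norms. In particular, every $C^1$ Hamiltonian is admissible, Lipschitz continuity is not enough when $d\ge2$, and for $d=1$ the exact condition is $H\in W^{1,2}_{loc}$. The proof measures $H$ by its conditional increments along martingales, in a form resembling the quasimartingale norms of Pham and Zhang \cite{PZ}. The method also shows that, for each Hamiltonian, the interpolation criterion of Lions, Seeger and Souganidis \cite{LSS} gives the optimal H\"older exponent of the driving path.
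\end{abstract}

\section{Introduction}

The Hamilton--Jacobi equation
\begin{equation}\label{HJ}
du=H(Du)\circ dW\quad\mbox{in }(0,1]\times\R^d,\qquad u(0,\cdot)=u_0,
\end{equation}
is the basic model in the theory of pathwise viscosity solutions of Lions and Souganidis \cite{LS1,LS2}. For an irregular path $W$, one solves it by regularizing $W$ and passing to the limit. By \cite{LS2}, this works for all continuous paths if and only if $H$ is a difference of convex functions (DC, for short). Better paths allow worse Hamiltonians. For $W\in C^\alpha$ it suffices that $H\in C^{2(1-\alpha)+\varepsilon}$, see Souganidis \cite{So}, where the need for the extra $\varepsilon$ is left open. For Brownian motion this requires $H\in C^{1,\varepsilon}$. The best results we know are those of Lions, Seeger and Souganidis \cite{LSS}, who give sufficient conditions in terms of the interpolation spaces between DC and continuous functions, and test them on the powers $|p|^\beta$. These works do not decide whether $C^1$ or Lipschitz Hamiltonians are admissible for Brownian noise, nor what the admissible class is.

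The main purpose of this paper is to answer these questions. We measure $H$ on a ball by the size of the smallest vector field $V$ such that
\[
|H(p)-H(q)|^2\le\langle V(p)-V(q),p-q\rangle .
\]
We prove that the solutions converge along all linear regularizations of the Brownian motion if and only if $H$ is a limit of smooth functions in the resulting norms. This class contains $C^1(\R^d)$, and hence functions beyond the reach of interpolation. For $d\ge2$ it does not contain all Lipschitz functions. For $d=1$ it is exactly $W^{1,2}_{loc}(\R)$, and for every other $H$ there is an initial datum for which all approximations blow up.

A related approach appears in Pham and Zhang \cite{PZ}. They characterize square integrable semimartingales, and Mokobodski's condition for two barriers, through a supremum of sums of conditional increments. An assumption that some decomposition exists is thereby replaced with a quantity that can be estimated from both sides. The DC condition is an assumption of the same kind. We consider the processes $H(P)$, where $P$ runs over bounded martingales, and we weight the conditional increments by the driving path. The resulting quantity is exactly the modulus of stability of (\ref{HJ}). We then compute its mean for Brownian paths, up to constants.

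The unweighted sums have an application as well. In the spirit of the barrier norm of \cite{PZ}, they measure the cost of placing a DC function between the barriers $H-\varepsilon$ and $H$, and this gives a converse to the interpolation criterion of \cite{LSS}.

Section 2 contains the norm estimates. In Section 3 we characterize wellposedness for Brownian noise, and in Section 4 we treat H\"older paths. Two examples are given in the Appendix.

\section{Norm Estimates for Hamiltonians}

Let $O_R$ be the closed ball of radius $R$ centered at $0\in\R^d$, and $|f|_R:=\sup_{O_R}|f|$. Let $\Lip_R$ be the set of $R$-Lipschitz functions on $\R^d$, and $\ell_R(x):=R|x|$. We denote by $\bC$ the space of continuous real paths on $[0,1]$ starting at $0$, and by $\bA$ the subspace of absolutely continuous paths. Hamiltonians are always continuous.

For $W\in\bA$ and $u_0\in\Lip_R$, the equation $u_t=H(Du)\dot W$ has a unique viscosity solution $u=S(H,W)u_0$ which is Lipschitz in $x$, see \cite{CIL,Is}. It satisfies $u(t,\cdot)\in\Lip_R$ and, for $u_0,\tilde u_0\in\Lip_R$,
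\begin{equation}\label{classical}
\|S(H,W)u_0-S(\tilde H,\tilde W)\tilde u_0\|_\infty\le\|u_0-\tilde u_0\|_\infty+\int_0^1\big|H\dot W_t-\tilde H\dot{\tilde W}_t\big|_R\,dt .
\end{equation}
This estimate is of no use for paths of infinite variation. We therefore ask:

(i) Which quantity governs the dependence of $u$ on $(H,W)$?

(ii) How large is it when $W$ is a Brownian path?

\subsection{Two preliminary lemmas}

The PDE arguments in this subsection are those of \cite{LS2}. We state their outcome in terms of martingales.

Let $S_F$ be the time one solution map of $u_t=F(Du)$. For convex Lipschitz $\Phi$, Hopf's formula \cite{BE,LR} reads
\[
S_F\Phi(x)=\sup_p\{p\cdot x+F(p)-\Phi^*(p)\},
\]
where $\Phi^*$ is the convex conjugate. Let $\cav$ denote the concave envelope on $O_R$. Let $\cM^n_R$ be the set of finitely valued backward martingales $P=(P_1,\dots,P_n)$ in $O_R$. That is,
\[
\sE_{i+1}[P_i]=P_{i+1},\qquad\mbox{where }\ \sE_{i+1}:=\sE[\,\cdot\,|P_{i+1},\dots,P_n].
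\]
These live on auxiliary probability spaces, with expectation $\sE$. The symbol $\E$ is reserved for the Brownian motion.

\begin{lem}\label{lem-Hopf}
Let $F_1,\dots,F_n$ be continuous. Set $\Phi_0:=\ell_R$, $\psi_0:=0$, and
\[
\Phi_i:=S_{F_i}\Phi_{i-1},\qquad\psi_i:=\cav(\psi_{i-1}+F_i).
\]
Then
\begin{gather}
\Phi_i(x)=\max_{p\in O_R}\{p\cdot x+\psi_{i-1}(p)+F_i(p)\}=\max_{p\in O_R}\{p\cdot x+\psi_i(p)\},\label{Hopf1}\\
\Phi_n(0)=\max_{O_R}\psi_n=\sup_{P\in\cM^n_R}\sum_{i=1}^n\sE[F_i(P_i)].\label{Hopf2}
\end{gather}
\end{lem}

\begin{proof}
If $f$ is bounded and upper semicontinuous on $O_R$, so is $\cav f$, and $\cav f(p)$ is the maximum of $\sE[f(X)]$ over finitely valued $X\in O_R$ with mean $p$. By Hopf's formula and induction, $\Phi_i^*$ equals $-\psi_i$ on $O_R$ and $+\infty$ outside. This gives (\ref{Hopf1}). Conditioning on $P_n$ and using induction again, we see that $\psi_n(p)$ is the supremum of $\sum_i\sE[F_i(P_i)]$ over $P\in\cM^n_R$ with mean $p$. This gives (\ref{Hopf2}).
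\end{proof}

\begin{lem}\label{lem-double}
For continuous $F_i,G_i$ and $u_0\in\Lip_R$,
\[
S_{F_n}\cdots S_{F_1}u_0-S_{G_n}\cdots S_{G_1}u_0\le\sup_{P\in\cM^n_R}\sum_{i=1}^n\sE[(F_i-G_i)(P_i)].
\]
\end{lem}

\begin{proof}
Let $u,v,\Phi$ be Lipschitz solutions with Hamiltonians $F$, $G$, $F-G$, respectively. By the doubling lemma, see \cite{CIL}, $u(t,x)-v(t,y)$ is a subsolution of $z_t=F(D_xz)-G(-D_yz)$. The function $\Phi(t,x-y)$ solves the same equation. By comparison, the inequality $u(t,x)-v(t,y)\le\Phi(t,x-y)$ persists if it holds at $t=0$. Start from $u_0(x)-u_0(y)\le\ell_R(x-y)$, apply this $n$ times, set $x=y$, and use (\ref{Hopf2}).
\end{proof}

\subsection{Conditional increments along martingales}

Let $W\in\bC$, $\pi:0=t_0<\dots<t_n=t\le1$, and $P\in\cM^n_R$. Define
\begin{align}
I(H,W;\pi,P)&:=\sum_{i=1}^n\sE[H(P_i)]\,(W_{t_i}-W_{t_{i-1}})\label{I1}\\
&\ =W_t\,\sE[H(P_n)]+\sE\Big[\sum_{i=1}^{n-1}W_{t_i}\big(\sE_{i+1}[H(P_i)]-H(P_{i+1})\big)\Big].\label{I2}
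\end{align}
The second line is a summation by parts. We set
\[
\Theta_R(H,W;t):=\sup_{\pi,P}I(H,W;\pi,P),\qquad\La_R(H,W):=\sup_{t,\pi,P}|I(H,W;\pi,P)|.
\]
These definitions make sense for any bounded $H$ on $O_R$. The quantity $\La_R$ is a seminorm, possibly infinite, in each argument, and it is lower semicontinuous in $W\in\bC$. Its unweighted counterpart is the conditional variation
\[
\CV_R(n,H):=\sup_{P\in\cM^n_R}\sE\Big[\sum_{i=1}^{n-1}\big|\sE_{i+1}[H(P_i)]-H(P_{i+1})\big|\Big].
\]

\begin{rem}
The last sum is the one whose second moment enters the norm of \cite{PZ}, applied here to the process $H(P)$. A martingale criterion of this type for DC functions is due to Kalton, Konyagin and Vesel\'y \cite{KKV}. The weights in (\ref{I2}) allow cancellations, so $\La_R(H,W)$ can be finite when $H$ is far from DC.
\end{rem}

Let $\|G\|_{DC,R}$ be the infimum of $|g_1|_R+|g_2|_R$ over convex $g_1,g_2$ on $O_R$ with $G=g_1-g_2$. It is finite for smooth $G$. The conditional increments of a convex $g$ are nonnegative, so $\CV_R(n,g)\le2|g|_R$. Thus (\ref{I2}) and (\ref{I1}) give
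\begin{equation}\label{easy}
\La_R(G,W)\le3\|G\|_{DC,R}\|W\|_\infty,\qquad
|H|_R\|W\|_\infty\le\La_R(H,W)\le|H|_R\int_0^1|dW|,
\end{equation}
where the lower bound comes from constant martingales.

The next result answers question (i). Its first part shows that the bound in its second part is attained when $\tilde W=0$.

\begin{prop}\label{prop-modulus}
Let $W,\tilde W\in\bA$ and $u_0\in\Lip_R$. Then
\begin{gather}
[S(H,W)(\pm\ell_R)](t,0)=\pm\,\Theta_R(H,\pm W;t),\label{cone}\\
\|S(H,W)u_0-S(\tilde H,\tilde W)u_0\|_\infty\le\La_R(H,W-\tilde W)+\La_R(H-\tilde H,\tilde W).\label{modulus}
\end{gather}
If $W$ is linear on the intervals of a partition $\pi$ of $[0,t]$, then $\pi$ alone suffices in the definition of $\Theta_R(H,W;t)$.
\end{prop}

\begin{proof}
By (\ref{classical}) and (\ref{easy}) we may assume that the paths are piecewise linear. Let $\pi$ contain all the corners of $W$ in $[0,t]$. Lemma \ref{lem-Hopf} with $F_i=(W_{t_i}-W_{t_{i-1}})H$ gives
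\[
[S(H,W)\ell_R](t,0)=\sup_PI(H,W;\pi,P).
\]
Any partition can be refined to contain the corners without changing $I$, by repeating entries of $P$. This proves the last assertion, and (\ref{cone}) with the plus sign. For the minus sign, note that if $u$ is a solution for $(H,W)$, then $-u(t,-x)$ is a solution for $(H,-W)$. Finally, (\ref{modulus}) follows from Lemma \ref{lem-double}, by changing first the path and then the Hamiltonian.
\end{proof}

\subsection{Brownian paths}

Let $B$ be a standard Brownian motion. For a bounded operator $T$ on $L^2[0,1]$, let $TB$ be the continuous version of $t\mapsto\int_0^1T\mathbf 1_{[0,t]}\,dB$.

\begin{lem}\label{lem-Gauss}
(i) $\E[\La_R(H,TB)]\le\|T\|\,\E[\La_R(H,B)]$.

(ii) Let $X$ be $\La_R(H,TB)$ or $\Theta_R(H,TB;1)$. Then either $X=\infty$ a.s., or $X$ is square integrable with variance at most $\|T\|^2|H|_R^2$.
\end{lem}

\begin{proof}
Since $\bC$ is separable, the suprema may be taken over a fixed countable family. Each $I(H,TB;\pi,P)$ has the form $\int_0^1Tm\,dB$, for a step function $m$ with $|m|\le|H|_R$. So (i) is the Sudakov--Fernique inequality. By the Gaussian Poincar\'e inequality, each finite maximum has variance at most $\|T\|^2|H|^2_R$. Then (ii) follows by monotone convergence, according to whether the means are unbounded or bounded. See \cite{BLM,Ch} for the two inequalities.
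\end{proof}

We now introduce the norm that answers question (ii). Consider all maps $V:O_R\to\R^d$ such that
\begin{equation}\label{V}
|H(p)-H(q)|^2\le\langle V(p)-V(q),p-q\rangle\quad\mbox{for all }p,q\in O_R .
\end{equation}
With the convention $\inf\emptyset=\infty$, define
\begin{equation}\label{norm}
[H]_R^2:=\inf_VR\,|V|_R,\qquad\|H\|_R:=|H|_R+[H]_R .
\end{equation}
The triangle inequality follows by considering $(1+\lambda)V_1+(1+\lambda^{-1})V_2$ for $\lambda>0$.

\begin{rem}
The following formal computation motivates (\ref{V}); it is not used below. The It\^o correction in (\ref{HJ}) is $\frac12\langle D^2u\,DH(Du),DH(Du)\rangle$. For convex $u$, condition (\ref{V}) bounds it by $\frac12\operatorname{div}[V(Du)]$, the divergence of a bounded field. By Proposition \ref{prop-modulus}, convex solutions control all the others.
\end{rem}

The core of the paper is the following two sided estimate.

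\begin{thm}\label{thm-est}
There are universal constants $c,C>0$ such that, for all $H\in C(\R^d)$ and $R>0$,
\begin{equation}\label{est}
c\,\|H\|_{R/2}\le\E[\La_R(H,B)]\le C\sqrt d\,\|H\|_R .
\end{equation}
\end{thm}

\begin{proof}
(i) We start with the upper bound. Let $V$ be bounded and satisfy (\ref{V}). Let $\gamma$ be the centered Gaussian density on $\R^d$ with covariance $r^2I_d$. Then $\int|x|\gamma\,dx\le r\sqrt d$ and $\int|D\gamma|\,dx\le\sqrt d/r$. Given a bounded function $\psi$ on $O_R$, put
\[
U(s,x):=\sup_{p\in O_R}\{p\cdot x+sH(p)+\psi(p)\},\qquad f(s):=\int U(s,x)\gamma(x)\,dx .
\]
We claim that
\begin{equation}\label{onestep}
f(s)+f(-s)-2f(0)\le s^2\,|V|_R\sqrt d/r .
\end{equation}

To see this, we smooth the maximum, as in Chatterjee's proof of the Sudakov--Fernique inequality \cite{Ch}. For a finite set $E\subset O_R$ and $\lambda>0$, let
\[
U^\lambda:=\frac1\lambda\log\sum_{p\in E}e^{\lambda(p\cdot x+sH(p)+\psi(p))},\qquad
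w_p:=e^{\lambda(p\cdot x+sH(p)+\psi(p)-U^\lambda)} .
\]
Then $\sum_pw_p=1$ and $D_xw_p=\lambda w_p(p-\sum_qw_qq)$. Hence
\begin{align*}
\partial_s^2U^\lambda&=\frac\lambda2\sum_{p,q}w_pw_q|H(p)-H(q)|^2\\
&\le\frac\lambda2\sum_{p,q}w_pw_q\langle V(p)-V(q),p-q\rangle=\operatorname{div}_x\Big(\sum_pw_pV(p)\Big).
\end{align*}
Integrating by parts, we get $\partial_s^2\int U^\lambda\gamma\,dx\le|V|_R\sqrt d/r$. So (\ref{onestep}) holds with $U^\lambda$ in place of $U$. Let $\lambda\to\infty$, and then let $E$ increase to a countable set for which the points $(p,\psi(p))$ are dense in the graph of $\psi$. This proves (\ref{onestep}).

Now fix a partition of $[0,1]$, write $\Delta_i:=B_{t_i}-B_{t_{i-1}}$, and apply Lemma \ref{lem-Hopf} with $F_i=\Delta_iH$. For $\psi=\psi_{i-1}$, formula (\ref{Hopf1}) says that $\Phi_{i-1}=U(0,\cdot)$ and $\Phi_i=U(\Delta_i,\cdot)$. Since $\Delta_i$ is symmetric and independent of $\psi_{i-1}$, (\ref{onestep}) yields
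\[
\E\int\Phi_i\gamma\,dx\le\E\int\Phi_{i-1}\gamma\,dx+(t_i-t_{i-1})\frac{|V|_R\sqrt d}{2r}.
\]
As $\Phi_n$ is convex, Jensen's inequality gives
\[
\E[\Phi_n(0)]\le\E\int\Phi_n\gamma\,dx\le\sqrt d\Big(Rr+\frac{|V|_R}{2r}\Big).
\]
By (\ref{Hopf2}) and the continuity of $B$, $\Phi_n(0)$ increases to $\Theta_R(H,B;1)$ along the dyadic partitions. Optimizing over $r$ and $V$, we obtain
\begin{equation}\label{Theta}
\E[\Theta_R(H,B;1)]\le\sqrt{2d}\,[H]_R .
\end{equation}

A pair $(\pi,P)$ ending at $t<1$ can be extended by $t_{n+1}:=1$ and $P_{n+1}:=\sE[P_n]$. This changes $I$ by at most $2|H|_R\|B\|_\infty$. Moreover, $\Theta_R(H,\pm B;1)\ge-|H(0)B_1|$. Therefore
\[
\La_R(H,B)\le\Theta_R(H,B;1)+\Theta_R(H,-B;1)+3|H|_R\|B\|_\infty .
\]
Since $\E\|B\|_\infty\le2$, we get
\begin{equation}\label{LaTheta}
\E[\La_R(H,B)]\le2\,\E[\Theta_R(H,B;1)]+6|H|_R .
\end{equation}
Together with (\ref{Theta}), this proves the upper bound.

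\medskip
(ii) We turn to the lower bound, with radii $R$ and $2R$. Put $\La:=\La_{2R}(H,B)$ and assume $\E[\La]<\infty$. By (\ref{easy}),
\begin{equation}\label{supH}
|H|_{2R}\,|B_1|\le\La .
\end{equation}
Hence $|H|_{2R}\le\sqrt{\pi/2}\,\E[\La]$, and Lemma \ref{lem-Gauss} (ii) gives $M:=\E[\La^2]\le(1+\frac\pi2)(\E[\La])^2$. It thus suffices to prove
\begin{equation}\label{goal}
[H]_R^2\le5M .
\end{equation}
Let $E\subset O_R$ be finite, and let $c_{pq}=c_{qp}\ge0$ be weights on the pairs of distinct points of $E$. We claim that
\begin{equation}\label{claim}
\sum_{\{p,q\}\subset E}c_{pq}|H(p)-H(q)|^2\le\frac{5M}R\sum_{p\in E}|f_p|,\quad\mbox{where }f_p:=\sum_{q\in E}c_{pq}(p-q).
\end{equation}
We prove this in Steps 1--3, and deduce (\ref{goal}) in Step 4.

\medskip
{\it Step 1.} We construct a reversible random walk which is a martingale. Regard the pairs with $c_{pq}>0$ as edges, and remove the isolated points from $E$. For each $p$ with $f_p\ne0$, attach to $p$ a new vertex $p^*$, called a leaf, with
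\[
\mbox{position }\ p+Rf_p/|f_p|\in O_{2R}\qquad\mbox{and weight }\ c_{pp^*}:=|f_p|/R .
\]
Leaves are distinct vertices even when positions coincide, and $H$ is evaluated at the position of a vertex. Put
\[
\beta:=\sum_pc_{pp^*}=\frac1R\sum_p|f_p| .
\]
On each connected component of $E$ we have $\sum_p\langle f_p,p\rangle=\sum_{\{p,q\}}c_{pq}|p-q|^2>0$. So every component has a leaf.

Let $X$ be the walk which jumps along edges with probabilities proportional to the weights, and which is absorbed at the leaves. It is absorbed in finite time. Its position is a martingale in $O_{2R}$, because the leaf edge at $p$ contributes $f_p$ to the weighted sum of displacements and the other edges contribute $-f_p$.

For functions on the vertices, define
\begin{align*}
Lg(p)&:=\sum_{q\sim p}c_{pq}\big(g(q)-g(p)\big),\qquad p\in E,\\
\cE(g,g')&:=\sum_{\rm edges}c_{pq}\big(g(p)-g(q)\big)\big(g'(p)-g'(q)\big),
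\end{align*}
and $\cE(g):=\cE(g,g)$. Both sums include the leaves. If $g'$ vanishes on the leaves, then
\begin{equation}\label{Green}
\cE(g,g')=-\sum_{p\in E}g'(p)Lg(p).
\end{equation}
Let $h(p):=\sE^p[H(X_\infty)]$, where $\sE^p$ refers to the walk started at $p$, and let $H^0:=H-h$. Then $Lh=0$ and $H^0$ vanishes on the leaves. By (\ref{Green}), $\cE(h,H^0)=0$, and $h$ minimizes $\cE$ among the functions equal to $H$ on the leaves. Compare $h$ with the one that vanishes on $E$, and use (\ref{supH}). We obtain
\begin{equation}\label{split}
\cE(H)=\cE(H^0)+\cE(h),\qquad\cE(h)\le\beta|H|_{2R}^2\le\beta M .
\end{equation}

{\it Step 2.} We express $\cE(H^0)$ through a reflected scheme. Let $\Delta_i:=B_{i/n}-B_{(i-1)/n}$, $y_0:=0$, and
\[
z_i:=y_{i-1}+\Delta_iH^0,\qquad y_i(p):=\sup_\tau\sE^p[z_i(X_\tau)],\qquad k_i:=y_i-z_i .
\]
Here the path of $B$ is frozen, and $\tau$ runs over the stopping times of $X$. All these functions vanish on the leaves. By the theory of optimal stopping for finite chains, the first entrance into $\{k_i=0\}$ is optimal, and on $E$
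\[
y_i\ge0,\qquad Ly_i\le0,\qquad k_i\ge0,\qquad k_i\,Ly_i=0 .
\]
By (\ref{Green}), $\cE(y_i,k_i)=0$, and so $\cE(z_i)=\cE(y_i)+\cE(k_i)$. Since $\Delta_i$ is centered and independent of $y_{i-1}$, we also have $\E[\cE(z_i)]=\E[\cE(y_{i-1})]+\cE(H^0)/n$. Summing over $i$,
\begin{equation}\label{energy}
\cE(H^0)=\E[\cE(y_n)]+\E\Big[\sum_{i=1}^n\cE(k_i)\Big].
\end{equation}

{\it Step 3.} We estimate the two terms in (\ref{energy}). Start the walk at $p$, and use the optimal rules for $z_n,\dots,z_1$ one after another. This gives stopping times $\tau_n\le\dots\le\tau_1$ such that
\[
y_n(p)=\sum_{i=1}^n\Delta_i\,\sE^p[H^0(X_{\tau_i})]=\sum_{i=1}^n\Delta_i\,\sE^p[H(X_{\tau_i})]-B_1h(p).
\]
By optional sampling, the positions of $X_{\tau_1},\dots,X_{\tau_n}$ form an element of $\cM^n_{2R}$. With (\ref{supH}) we conclude that $0\le y_n\le2\La$.

Since $-Ly_n\ge0$, the energy of $y_n$ is controlled by its supremum, as in the supermartingale estimate of \cite[Lemma 2.2]{PZ}:
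\begin{equation}\label{yn}
\cE(y_n)=\sum_{p\in E}y_n(p)\big(-Ly_n(p)\big)\le2\La\sum_{p\in E}\big(-Ly_n(p)\big)=2\La\sum_pc_{pp^*}y_n(p)\le4\beta\La^2 .
\end{equation}
Next, $Ly_{i-1}\le0$ implies $y_i\le y_{i-1}+|\Delta_i|\max|H^0|$. Hence $0\le k_i\le2|\Delta_i|\max|H^0|$. Moreover, $\sum_ik_i=y_n-B_1H^0$. Thus, with constants that depend on the graph and on $H$ but not on $n$,
\[
\sum_i\cE(k_i)\le C_1\sum_{p\in E}\sum_ik_i(p)^2\le C_2\,(\La+|B_1|)\max_i|\Delta_i| .
\]
By the Cauchy--Schwarz inequality, the mean of the right side tends to $0$ as $n\to\infty$. So (\ref{energy}) and (\ref{yn}) give $\cE(H^0)\le4\beta M$. By (\ref{split}) we have $\cE(H)\le5\beta M$, which implies (\ref{claim}).

\medskip
{\it Step 4.} We use the duality between stresses and expansive motions known from rigidity theory, see \cite{RW}. Put $\kappa:=5M/R$. For $V:E\to O_\kappa$, let
\[
J(c,V):=\sum_{\{p,q\}\subset E}c_{pq}\Big(\langle V(p)-V(q),p-q\rangle-|H(p)-H(q)|^2\Big).
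\]
The terms containing $V$ add up to $\sum_p\langle V(p),f_p\rangle$. So (\ref{claim}) says that $\max_VJ(c,V)\ge0$ for every $c$. Restrict $c$ to the weights of total mass one. By the minimax theorem, there is one $V$ with $J(c,V)\ge0$ for all such $c$. This $V$ satisfies the inequality in (\ref{V}) for all $p,q\in E$.

Since $E$ is an arbitrary finite set, Tychonoff's theorem yields a map $V:O_R\to O_\kappa$ satisfying (\ref{V}). This proves (\ref{goal}).
\end{proof}

\section{Wellposedness under Brownian Noise}

In this section we study (\ref{HJ}) with $W=B$. As in \cite{LS2,LSS}, a solution is a limit of solutions driven by regular paths.

\begin{defn}\label{defn-wp}
A regularization of $B$ is a sequence $W^n=T_nB$, where the $T_n$ are Hilbert--Schmidt operators on $L^2[0,1]$ and $T_nf\to f$ for every $f$. We say that (\ref{HJ}) is well posed for Brownian noise if, for every regularization and every Lipschitz $u_0$, the functions $S(H,W^n)u_0$ converge locally uniformly in probability.
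\end{defn}

The Hilbert--Schmidt property gives $W^n\in\bA$ a.s., and $\sup_n\|T_n\|<\infty$ by the uniform boundedness principle. Mollification, truncation of the Fourier series and piecewise linear interpolation are regularizations. We write $B^n=\Pi_nB$ for the interpolation on the grid of mesh $2^{-n}$, where $\Pi_n$ averages over the intervals of that grid.

We can now state the characterization.

\begin{thm}\label{thm-wp}
For $H\in C(\R^d)$, the following statements are equivalent:

(i) Equation (\ref{HJ}) is well posed for Brownian noise;

(ii) $\E[\La_R(H,B-B^n)]\to0$ for every $R$;

(iii) $\inf_{G\in C^\infty(\R^d)}\|H-G\|_R=0$ for every $R$.

\noindent When they hold, the limit $S(H,B)u_0$ is defined for all Lipschitz $u_0$ outside a single null set. For every regularization,
\begin{equation}\label{WZ}
\sup_{u_0\in\Lip_R}\|S(H,W^n)u_0-S(H,B)u_0\|_\infty\le\La_R(H,W^n-B)\longrightarrow0\quad\mbox{in }L^1 .
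\end{equation}
If $\tilde H$ also satisfies (iii) and $u_0,\tilde u_0\in\Lip_R$, then
\begin{equation}\label{stab}
\E\big[\|S(H,B)u_0-S(\tilde H,B)\tilde u_0\|_\infty\big]\le\|u_0-\tilde u_0\|_\infty+C\sqrt d\,\|H-\tilde H\|_R .
\end{equation}
\end{thm}

When the norm is infinite, no method of approximating the path can succeed.

\begin{thm}\label{thm-blowup}
Assume $\|H\|_R=\infty$. Then, almost surely, for every sequence $W^n\in\bA$ converging uniformly to $B$,
\[
[S(H,W^n)\ell_{2R}](1,0)\longrightarrow\infty .
\]
\end{thm}

\begin{cor}\label{cor-main}
(i) Equation (\ref{HJ}) is well posed for Brownian noise for every $H\in C^1(\R^d)$.

(ii) For $d=1$, it is well posed if and only if $H\in W^{1,2}_{loc}(\R)$.

(iii) For $H(p)=h(|p|)$, it is well posed if and only if $h\in W^{1,2}(0,R)$ for all $R$.

\noindent If the condition in (ii) or (iii) fails, then Theorem \ref{thm-blowup} applies for some $R$.
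\end{cor}

Before giving the proofs, we comment on the scope of these results.

\begin{rem}
(i) The power $|p|^\beta$ is admissible exactly when $\beta>\frac12$, and there is blow up at $\beta=\frac12$. There is also blow up for $\sum_k2^{-k}\sin(2^kp)$, which is H\"older continuous of every order below one.

(ii) For $d=1$ and for radial $H$, the corollary shows that the answer does not depend on which regularizations are allowed in Definition \ref{defn-wp}. For general $H$ in $d\ge2$, all the norms can be finite while Theorem \ref{thm-wp} (iii) fails. A particular scheme may then converge for particular data. Example \ref{eg-Lip} gives a Lipschitz $H$ of this kind, for which no scheme yields continuous dependence on $u_0$ under locally uniform convergence.

(iii) Sufficiency extends to $du=\sum_{j=1}^mH^j(Du)\circ dB^j$, where each $H^j$ satisfies Theorem \ref{thm-wp} (iii) and each $B^j$ is regularized separately. Indeed, by Lemma \ref{lem-double}, two solutions with the same datum in $\Lip_R$ differ by at most $\sum_j\La_R(H^j,W^j-\tilde W^j)$, and (\ref{WZ}) controls each term.
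\end{rem}

\subsection{Proofs of Theorems \ref{thm-wp} and \ref{thm-blowup}}

\begin{proof}[Proof of Theorem \ref{thm-wp}]
{\it Step 1.} Assume (iii), and let $W^n=T_nB$ be a regularization. The centered Gaussian processes $W^n-B$ tend to $0$ in $L^2$ at each time. Their increments over $[s,t]$ have variance at most $(1+\|T_n\|)^2(t-s)$. By Kolmogorov's criterion their $C^{1/4}$ norms are bounded in $L^2$, and so $\E\|W^n-B\|_\infty\to0$.

For smooth $G$, Lemma \ref{lem-Gauss} (i), Theorem \ref{thm-est} and (\ref{easy}) give
\[
\E[\La_R(H,W^n-B)]\le C\sqrt d\,(1+\|T_n\|)\,\|H-G\|_R+3\|G\|_{DC,R}\,\E\|W^n-B\|_\infty .
\]
Let $n\to\infty$, and then take the infimum over $G$. We find that $\E[\La_R(H,W^n-B)]\to0$.

In particular, along a subsequence, $\La_R(H,B^n-B)\to0$ for all $R$, almost surely. On this event, (\ref{modulus}) shows that $S(H,B^n)u_0$ is uniformly Cauchy along the subsequence, for every Lipschitz $u_0$. Call the limit $S(H,B)u_0$. Passing to the limit in (\ref{modulus}) gives (\ref{WZ}), and hence (i). With (\ref{classical}), it also gives
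\[
\|S(H,B)u_0-S(\tilde H,B)\tilde u_0\|_\infty\le\|u_0-\tilde u_0\|_\infty+\La_R(H-\tilde H,B).
\]
Then (\ref{stab}) follows from Theorem \ref{thm-est}.

\medskip
{\it Step 2.} Assume (i), and fix $R$. By (\ref{cone}), for every regularization, $\La_R(H,W^n)$ converges in probability to a finite random variable. Two regularizations can be interlaced, so this limit is the same for all of them. By Lemma \ref{lem-Gauss} (ii), the variances are bounded along each regularization. Together with convergence in probability, this bounds the means, and hence the second moments. Therefore $\E[\La_R(H,W^n)]\to a$, where $a<\infty$ does not depend on the regularization.

Take any $\lambda>0$ and any integers $k_n\ge n$. The operators $\Pi_n+\lambda(\Pi_{k_n}-\Pi_n)$ define a regularization. By the triangle inequality,
\[
\lambda\limsup_{n\to\infty}\E[\La_R(H,B^{k_n}-B^n)]\le2a .
\]
Since $\lambda$ and $(k_n)$ are arbitrary, $\sup_{k\ge n}\E[\La_R(H,B^k-B^n)]\to0$. Lower semicontinuity and Fatou's lemma now give (ii).

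\medskip
{\it Step 3.} Assume (ii). For $\delta\le1$, let $H^\delta$ be the convolution of $H$ with a smooth probability density supported in $O_\delta$. A translate of a martingale is a martingale, so $\La_R(H^\delta,W)\le\La_{R+1}(H,W)$ for all $W$. Write $B=(B-B^n)+B^n$ and use (\ref{easy}) to get
\[
\E[\La_R(H-H^\delta,B)]\le2\,\E[\La_{R+1}(H,B-B^n)]+2^{n/2}|H-H^\delta|_R .
\]
Let $\delta\to0$ and then $n\to\infty$. The left side tends to $0$ with $\delta$. By the lower bound in Theorem \ref{thm-est}, $\|H-H^\delta\|_{R/2}\to0$. This is (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-blowup}]
By Theorem \ref{thm-est} and (\ref{LaTheta}), $\E[\Theta_{2R}(H,B;1)]=\infty$. By Lemma \ref{lem-Gauss} (ii), $\Theta_{2R}(H,B;1)=\infty$ a.s. Since $\Theta_{2R}(H,\cdot\,;1)$ is lower semicontinuous on $\bC$, the result follows from (\ref{cone}).
\end{proof}

\subsection{Proof of Corollary \ref{cor-main}}

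We need some elementary bounds on the seminorm.

\begin{lem}\label{lem-compute}
(i) If $H$ is $K$-Lipschitz on $O_R$, then $[H]_R\le KR$.

(ii) Let $[H]_R<\infty$, and let $\{p+se:s\in J\}$ be a segment in $O_R$ with $|e|=1$. Then $s\mapsto H(p+se)$ belongs to $W^{1,2}(J)$, and
\[
\int_J\Big|\frac d{ds}H(p+se)\Big|^2ds\le\frac2R[H]_R^2 .
\]

(iii) If $d=1$ and $H\in W^{1,2}(-R,R)$, then $[H]_R^2=\frac R2\int_{-R}^R|H'|^2$.

(iv) If $H(p)=h(|p|)$ with $h\in W^{1,2}(0,R)$, then $[H]_R^2\le R\int_0^R|h'|^2$.
\end{lem}

\begin{proof}
For (i), take $V(p)=K^2p$.

For (ii), let $s_0<\dots<s_n$ be points of $J$ and $p_j:=p+s_je$. By (\ref{V}),
\[
\sum_j\frac{|H(p_j)-H(p_{j-1})|^2}{s_j-s_{j-1}}\le\langle V(p_n)-V(p_0),e\rangle\le2|V|_R .
\]
The left side is the Dirichlet integral of the piecewise linear interpolation. Let the mesh tend to zero and use weak compactness in $W^{1,2}(J)$.

For (iii), take $V(p)=\int_{-R}^p|H'|^2-\frac12\int_{-R}^R|H'|^2$ and apply the Cauchy--Schwarz inequality. The reverse bound is (ii).

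For (iv), let $v(r):=\int_0^r|h'|^2$ and $V(p):=v(|p|)p/|p|$, with $V(0):=0$. Since $v\ge0$,
\[
\langle V(p)-V(q),p-q\rangle\ge\big(v(|p|)-v(|q|)\big)(|p|-|q|)\ge|H(p)-H(q)|^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
We check Theorem \ref{thm-wp} (iii). For $H\in C^1(\R^d)$, or $H\in W^{1,2}_{loc}(\R)$, mollify $H$ and use Lemma \ref{lem-compute} (i) or (iii). In the radial case, approximate $h$ in $W^{1,2}(0,R)$ by smooth functions that are constant near $0$, and use Lemma \ref{lem-compute} (iv).

If the Sobolev condition fails, then $[H]_R=\infty$ for some $R$ by Lemma \ref{lem-compute} (ii). So Theorem \ref{thm-blowup} applies.
\end{proof}

\section{Equations Driven by H\"older Paths}

We now return to deterministic paths. Define
\[
K_R(n,H):=\inf_G\big\{\|G\|_{DC,R}+n|H-G|_R\big\}.
\]
On $O_R$, the interpolation space $(DC,C)_{\alpha,q}$ consists of those $H$ for which the sequence $2^{-k\alpha}K_R(2^k,H)$, $k\ge0$, is in $\ell^q$. This is the scale used in \cite{LSS}.

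To bound $K_R$, one has to find a DC function between two barriers close to $H$. As with Mokobodski's condition in \cite{PZ}, sums of conditional increments decide whether this is possible. Let $Z^n$ be the piecewise linear path that takes the values $0,1,0,\dots,1,0$ at the times $j/(2n)$, $0\le j\le2n$.

\begin{thm}\label{thm-K}
For all $H$, $R$ and $n\ge1$,
\[
\La_R(H,Z^n)\le|H|_R+\CV_R(2n,H)\le4K_R(n,H)\le16\,\La_R(H,Z^n).
\]
\end{thm}

\begin{proof}
The first inequality follows from (\ref{I2}) and the last assertion of Proposition \ref{prop-modulus}. For the second, note that the seminorm $|\cdot|_R+\CV_R(2n,\cdot)$ is at most $3\|G\|_{DC,R}$ at $G$, and at most $4n|H-G|_R$ at $H-G$.

For the third, we average alternating envelopes of the kind used by Bismut \cite{Bi} for Dynkin games. Let $\La:=\La_R(H,Z^n)$, $b_0:=0$, and
\[
a_j:=\cav(b_{j-1}+H),\qquad b_j:=\cav(a_j-H),\qquad j=1,\dots,n .
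\]
Then $b_{j-1}+H\le a_j\le b_j+H$. With (\ref{Hopf2}), this gives $0\le b_1\le\dots\le b_n\le\La$. Also $|H|_R\le\La$ by (\ref{easy}), so $|a_j|_R\le2\La$. Hence $G:=\frac1n\sum_j(a_j-b_j)$ satisfies
\[
H-\frac\La n\le G\le H,\qquad\|G\|_{DC,R}\le3\La .
\]
Thus $K_R(n,H)\le4\La$.
\end{proof}

Part (i) below is the sufficient condition of \cite{LSS}, which we include for comparison. Part (ii) shows that its exponent cannot be improved for any $H$.

\begin{cor}\label{cor-Holder}
Let $0<\alpha<1$.

(i) If $\sup_nn^{-\alpha}K_R(n,H)<\infty$, then for each $\alpha'\in(\alpha,1]$ the map $\bA\ni W\mapsto S(H,W)u_0$ is Lipschitz from the $C^{\alpha'}$ norm to the uniform norm, uniformly in $u_0\in\Lip_R$.

(ii) Otherwise, there are piecewise linear paths $W^j\to0$ in $C^\alpha$ such that, for $u_0=\ell_R$ or $u_0=-\ell_R$, the sequence $S(H,W^j)u_0$ is unbounded on $[0,1]\times\{0\}$.
\end{cor}

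\begin{proof}
(i) Write $W=\sum_{k\ge0}Y^k$, where the partial sums are the dyadic interpolations of $W$. Then
\[
\|Y^k\|_\infty+2^{-k}\int_0^1|dY^k|\le C2^{-k\alpha'}\|W\|_{C^{\alpha'}} .
\]
By (\ref{easy}), $\La_R(H,Y^k)\le C2^{-k\alpha'}K_R(2^k,H)\|W\|_{C^{\alpha'}}$. Sum over $k$, and use lower semicontinuity and (\ref{modulus}).

(ii) Choose $n_j$ with $A_j:=n_j^{-\alpha}K_R(n_j,H)\to\infty$, and put $W^j:=A_j^{-1/2}n_j^{-\alpha}Z^{n_j}$. Then $W^j\to0$ in $C^\alpha$, while $\La_R(H,W^j)\ge A_j^{1/2}/4$ by Theorem \ref{thm-K}. Now apply (\ref{cone}).
\end{proof}

\section{Appendix}

Let $d\ge2$. Fix a smooth function $\chi$ supported in $(\frac23,\frac43)$ with $\chi(1)=1$. Both examples have the form
\begin{equation}\label{example}
H(p):=\sum_{k\ge1}a_k2^{-k}\chi(2^kp_2)\sin(2^kp_1).
\end{equation}
The terms have disjoint supports, and the $k$-th term has $C^1$ norm at most $C|a_k|$.

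The first example shows that $C^1$ cannot be replaced by Lipschitz in Corollary \ref{cor-main} (i).

\begin{eg}\label{eg-Lip}
Let $a_k=1$. Then $H$ is Lipschitz, and (\ref{HJ}) is not well posed for Brownian noise. Moreover, for the data $u_0^k:=|x_1|+2^{-k}x_2$ and $u_0^\infty:=|x_1|$, all uniform approximations of $B$ produce the same limits $u^k$ and $u^\infty$, but $u^k(1,0)$ does not converge to $u^\infty(1,0)$ in probability.
\end{eg}

\begin{proof}
On the line $\{(s,2^{-k},0,\dots,0)\}$, $H$ equals $h_k(s):=2^{-k}\sin(2^ks)$. For smooth $G$, Lemma \ref{lem-compute} (ii) and the Riemann--Lebesgue lemma give
\[
[H-G]_2^2\ge\liminf_{k\to\infty}\int_{-1}^1\big|\cos(2^ks)-\partial_1G(s,2^{-k},0,\dots,0)\big|^2ds\ge1 .
\]
So Theorem \ref{thm-wp} (iii) fails.

Since $H=0$ on $\{p_2=0\}$, we have $u^\infty(t,\cdot)=u_0^\infty$, and thus $u^\infty(1,0)=0$. For $u_0^k$, the equation reduces to the one dimensional equation with the smooth Hamiltonian $h_k$. By (\ref{easy}) and Proposition \ref{prop-modulus}, the limit exists and $u^k(1,0)=\Theta_1(h_k,B;1)$. By (\ref{LaTheta}) and Theorem \ref{thm-est},
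\[
2\,\E[u^k(1,0)]\ge c\,[h_k]_{1/2}-6\cdot2^{-k},
\]
and $[h_k]_{1/2}^2\to\frac18$ by Lemma \ref{lem-compute} (iii). Finally, the variance of $u^k(1,0)$ tends to $0$ by Lemma \ref{lem-Gauss} (ii).
\end{proof}

The second example shows that Corollary \ref{cor-main} (i) is not covered by the interpolation criteria.

\begin{eg}
Let $a_k=1/\log(k+1)$. Then $H\in C^1(\R^d)$. On $O_{10}$, however, $H$ belongs to no space $(DC,C)_{1/2,q}$ with $q<\infty$, and hence to no space $(DC,C)_{\alpha,q}$ with $\alpha<\frac12$.
\end{eg}

\begin{proof}
The series (\ref{example}) converges in $C^1$, since $a_k\to0$ and the supports are disjoint.

On the $k$-th line of the previous proof, run a simple random walk for $4^k$ steps of size $\pi2^{-k}$, starting from $s=\pi2^{-k-1}$. Stop it when it has moved a distance $2\pi$. It stays in $O_{10}$, and by Kolmogorov's inequality it is not stopped with probability at least $\frac34$. Each step changes the sign of $H$, and so has a conditional increment of size $2a_k2^{-k}$. Indexing the walk backward, we obtain $\CV_{10}(2\cdot4^k,H)\ge a_k2^k$. By Theorem \ref{thm-K},
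\[
2^{-k}K_{10}(4^k,H)\ge a_k/4,
\]
and this sequence is not in $\ell^q$ for any finite $q$.
\end{proof}

\end{document}
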